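\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\half}{\tfrac12}
\newcommand{\ov}{\overline}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Shocks selected by the Camassa--Holm equation]{On the shocks selected by the dissipative Camassa--Holm equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When its length scale $\ell$ goes to zero, the Camassa--Holm equation formally becomes the Burgers equation. We determine which Burgers shocks are limits of dissipative Camassa--Holm solutions. For arbitrary $H^1$ data, these solutions are bounded uniformly in $\ell$. If a weak limit solves the Burgers equation, then the left and right states $a,b$ of its shocks satisfy $a>0>b$ and $1/3\leqslant|b|/a\leqslant3$.

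Conversely, if the entropy solution is piecewise regular and its shocks satisfy these inequalities strictly, then the dissipative solutions converge strongly to it. The convergence holds through the formation of shocks and without any viscosity. It follows from an exact relation between the energy and the Casimir that are lost by wave breaking.
\end{abstract}

\medskip
{\bf AMS Classification:} 35B25; 35L65; 35L67; 35Q35; 37K10.

\medskip
{\bf Key words:} Camassa--Holm equation; singular limit; dissipative solutions; entropy solutions; wave breaking; relative entropy.

\tableofcontents

\section{Introduction}

Solutions of nonlinear conservation laws form shocks, and a regularization is justified only if it returns the entropy solution after that time. Viscosity does so, while dispersion in general does not \cite{LL}. Clamond and Dutykh \cite{CD} proposed a Hamiltonian regularization of the shallow-water system which is of neither type. Its scalar model is the regularized Burgers (rB) equation \cite{GJCP}
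\begin{equation}\label{rB}
u_t+u\,u_x=\ell^2\left[u_{txx}+2\,u_x\,u_{xx}+u\,u_{xxx}\right].
\end{equation}
Guelmame \cite{G1} proved that dissipative solutions of \eqref{rB}, and of its analogue for uniformly convex fluxes, converge to the entropy solution as $\ell\to0$. A rate was obtained in \cite{GH}. These solutions lose energy only when their slope blows up. Wave breaking alone is therefore able to dissipate the amount of energy that a shock requires.

The best known equation of this kind is the Camassa--Holm (CH) equation \cite{CH}
\begin{equation}\label{CH}
u_t+3\,u\,u_x=\ell^2\left[u_{txx}+2\,u_x\,u_{xx}+u\,u_{xxx}\right],
\end{equation}
whose formal limit is
\begin{equation}\label{B}
w_t+\left[\tfrac32\,w^2\right]_x=0.
\end{equation}
The proof in \cite{G1} relies on an Oleinik inequality that is uniform in $\ell$. No such inequality is available for \eqref{CH}, and the singular limit of its dissipative solutions is stated as an open problem in \cite{GH}. Convergence is known for a short time and smooth data \cite{LYZ}. It is also known when one adds a viscosity that dominates $\ell$ \cite{CK,Hw}. Recently, Guelmame \cite{G2} proved that strong convergence to the entropy solution fails after the first shock for smooth data whose momentum $u_0-\ell^2u_0''$ has one sign. Those solutions never break. Their oscillations have been studied through modulation theory and numerically \cite{AG,AGK}. To our knowledge, the case where breaking occurs has remained open in both directions.

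We show that the answer is decided shock by shock. Wave breaking sustains a shock with left state $a$ and right state $b$ when
\begin{equation}\label{sector}
a>0>b\qquad\text{and}\qquad\tfrac13\leqslant|b|/a\leqslant3,
\end{equation}
and only then. We prove that \eqref{sector} is necessary for all $H^1$ data. We prove that its strict form is sufficient for piecewise regular entropy solutions. For example, the datum $\operatorname{sech}x$ is the counterexample given in \cite{G2}, whereas for its derivative the CH solutions converge to the entropy solution for all time.

The necessity comes from the isospectral problem of \cite{CH}. Dissipation can destroy oscillations of the solutions of that problem, but it cannot create them. In the limit this gives a family of entropy inequalities with \emph{non-convex} entropies. We use the rotation number as in \cite{JM}, and a form of the spectral problem that contains the energy density, as in \cite{EK}.

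The sufficiency comes from a quantitative form of McKean's theorem \cite{McK}, which says that breaking requires positive momentum on the left of negative momentum. We show that on each side of a breaking curve the rate of energy loss is at least the square of the rate of loss of the Casimir $\int|u-\ell^2u_{xx}|^{1/2}\,\ud x$. We then combine the energy--Casimir method \cite{HMRW} with relative entropy around a shifted shock \cite{Daf,Leg}.

Section \ref{sec:cl} collects the conservation laws and Section \ref{sec:mr} states the results. Uniform estimates are derived in Section \ref{sec:ue}, and the necessary condition in Section \ref{sec:nec}. Section \ref{sec:pre} describes the weak limits, and Section \ref{sec:conv} proves the convergence.

\section{Conservation laws}\label{sec:cl}

Let $\mathfrak G=(2\ell)^{-1}e^{-|x|/\ell}$. Equation \eqref{CH} reads
\begin{equation}\label{CHw}
u_t+\sigma_x=0,\qquad\sigma=\half u^2+P,\qquad P=\mathfrak G*\left(u^2+\half\ell^2u_x^2\right).
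\end{equation}
It is invariant under $(x,u)\mapsto(-x,-u)$, which we call the \emph{reflection}. The scaling $(t,x)\mapsto(t/\ell,x/\ell)$ reduces it to the case $\ell=1$. The energy balance is
\begin{equation}\label{energy}
e_t+Q_x=-\mu,\qquad e=\half\left(u^2+\ell^2u_x^2\right),\qquad Q=u\left(\half\ell^2u_x^2+P\right).
\end{equation}
Here $\mu=0$ for smooth solutions, and $\mu$ is a nonnegative measure for dissipative ones, see \eqref{mu}. We set
\[
n=u-\ell u_x,\qquad B=P-\ell P_x-\half u^2,\qquad\cA f(x)=\frac1\ell\int_{-\infty}^xe^{(x'-x)/\ell}f(x')\,\ud x'.
\]
Then \eqref{CHw} and \eqref{energy} give
\begin{equation}\label{nB}
B+\ell B_x=\half n^2,\qquad n_t+[un+B]_x=0,\qquad\left[\half n^2\right]_t+\left[\half un^2+uB\right]_x=-\mu.
\end{equation}
In particular $B=\half\cA(n^2)$. Smooth solutions also satisfy $\varrho_t+[u\varrho]_x=0$, where
\[
m=u-\ell^2u_{xx},\qquad\varrho=\sqrt{|m|}.
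\]

A shock of \eqref{B} with states $a>0>b$ has the speed $s=\frac32(a+b)$. Define
\begin{equation}\label{g}
g_-=(a-s)\sqrt a,\qquad g_+=(s-b)\sqrt{|b|}.
\end{equation}
These are the rates at which $\sqrt{|w|}$ enters the shock from each side. Condition \eqref{sector} means that $g_\pm\geqslant0$. Expanding both sides, one checks that
\begin{equation}\label{RH}
\tfrac32a^2-sa=\tfrac32b^2-sb,\qquad\left(a^3-\half sa^2\right)-\left(b^3-\half sb^2\right)=\tfrac14(a-b)^3=g_-^2+g_+^2.
\end{equation}
The energy dissipated by the shock per unit time is thus $g_-^2+g_+^2$.

\section{Main results}\label{sec:mr}

\begin{definition}
A dissipative solution of \eqref{CH} is a function $u\in C([0,\infty)\times\R)\cap L^\infty([0,\infty),H^1(\R))$ that solves \eqref{CHw} in the sense of distributions and satisfies $u_x\leqslant C(1+1/t)$ and $\int e(t)\,\ud x\leqslant\int e(0)\,\ud x$.
\end{definition}

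For every datum in $H^1(\R)$ such a solution exists \cite{XZ,BC} and is unique \cite{Jam}. We take $0<\ell\leqslant1$ and denote by $u^\ell$ the dissipative solution with one of the following data:
\begin{itemize}
\item[(I)] $u^\ell(0)=u_0$, where $u_0\in H^1(\R)$. We then set $M=\|u_0\|_{L^\infty}+\|u_0'\|_{L^2}$.
\item[(II)] $u^\ell(0)=\mathfrak G*u_0$, where $u_0\in L^2(\R)\cap L^\infty(\R)$. We then set $M=\|u_0\|_{L^\infty}$.
\end{itemize}
In case (II) the initial momentum is $u_0$, which may be discontinuous. In both cases $\cA(n^2)\leqslant M^2$ at $t=0$, and $e(0)\to\half u_0^2$ in $L^1(\R)$.

\begin{thm}\label{thm:bound}
For all $t\geqslant0$ and $\ell\in(0,1]$, we have $|u^\ell|\leqslant8M$ and $\cA\big((n^\ell)^2\big)\leqslant32M^2$.
\end{thm}

\begin{thm}\label{thm:nec}
Assume that, along a sequence $\ell\to0$, $u^\ell$ converges in $\mathcal D'((t_1,t_2)\times\R)$ to a weak solution $w$ of \eqref{B}. Then the following hold in $(t_1,t_2)\times\R$.
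\begin{itemize}
\item $u^\ell\to w$ and $\ell u_x^\ell\to0$ in $L^2_{loc}$, and $w$ is an entropy solution.
\item For every real $c\neq0$, the function $\eta_c(w)=\sqrt{\max(2w/c-1,0)}$ satisfies
\begin{equation}\label{etac}
\left[\eta_c(w)\right]_t+\left[(w+c)\,\eta_c(w)\right]_x\leqslant0.
\end{equation}
\item For almost every $t$, each jump of $w(t,\cdot)$ satisfies \eqref{sector}.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}
In case {\rm(I)}, let $u_0\in C^1$. Assume that $u_0'$ attains its infimum at a single point $z$, and that $u_0(z)\neq0$. Let $T^*=-1/(3u_0'(z))$ and $\delta>0$. Then no subsequence of $(u^\ell)_\ell$ converges to the entropy solution in $\mathcal D'((T^*,T^*+\delta)\times\R)$.
\end{cor}

For the converse, let $w$ be the entropy solution of \eqref{B} with datum $u_0$. We call $(t_*,x_*)$ a \emph{birth point} if there is a point $z$, near which $u_0$ is $C^1$, such that
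\[
t_*=-\frac1{3u_0'(z)}>0,\qquad x_*=z+3t_*u_0(z),\qquad u_0'(y)-u_0'(z)\sim\kappa\,(y-z)^{2p}\quad\text{as }y\to z,
\]
with $\kappa>0$ and $p\in\mathbb N^*$, and if $w$ is continuous at $(t_*,x_*)$ with value $u_0(z)$. The usual formation of a shock corresponds to $p=1$.

\begin{definition}
We say that $w$ is piecewise regular on $[0,T]$ if there are finitely many disjoint Lipschitz curves $x=\gamma(t)$, defined up to time $T$, with the following properties.
\begin{itemize}
\item Each curve starts at a jump of $u_0$ or at a birth point.
\item The solution $w$ jumps across each curve, except at a birth point.
\item Off these curves, $w$ is locally Lipschitz. Its derivatives are bounded outside any neighborhood of the birth points.
\end{itemize}
\end{definition}

\begin{thm}\label{thm:conv}
Assume that $u_0$ has finitely many zeros and changes sign at each of them. In case {\rm(I)}, assume also that $u_0\in C^3$ and that the zeros are simple. Suppose that $w$ is piecewise regular on $[0,T]$, and that at each of its jumps
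\begin{equation}\label{strict}
a>0>b\qquad\text{and}\qquad\tfrac13<|b|/a<3.
\end{equation}
Then, as $\ell\to0$, we have $u^\ell\to w$ in $C([0,T],L^p_{loc}(\R))$ for all $p\in[1,\infty)$, and $\ell u_x^\ell\to0$ in $L^\infty([0,T],L^2_{loc}(\R))$.
\end{thm}

\begin{rem}\hfill
\begin{itemize}
\item The constants $1/3$ and $3$ are sharp. In case (II), let $u_0=ae^x$ for $x<0$ and $u_0=be^{-x}$ for $x>0$, with $a>0>b$. Convergence holds for a positive time if $1/3<|b|/a<3$. It fails at once if $|b|/a\notin[1/3,3]$.
\item Let $u_0=-\tanh x\,\operatorname{sech}x$. Then $u_0'(y)>u_0(y)/y$ for $y\neq0$, so no characteristic with $y\neq0$ focuses before it reaches $x=0$. The only shock is born at $(1/3,0)$ and has $b=-a$. Theorem \ref{thm:conv} applies in case (I) for every $T$.
\item Theorem \ref{thm:nec} needs no smoothness and no sign condition. It also rules out limits that are non-entropy weak solutions, a possibility left open in \cite{G2}.
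\item We do not prove convergence in the borderline cases $|b|/a\in\{1/3,3\}$, nor for entropy solutions that are not piecewise regular. We do not identify the weak limit when \eqref{sector} fails.
\end{itemize}
\end{rem}

\section{Uniform estimates}\label{sec:ue}

We use the Lagrangian description of Lemma \ref{lem:BC}, with $\ell=1$ in the proofs. Thus $y(t,\xi)$ is the path of the particle $\xi$, $U=u(t,y)$, and $\tau(\xi)$ is its breaking time. For $t<\tau$ we have $y_\xi=\alpha^2$ and $\half u_x^2\,y_\xi=2\alpha_t^2$. The time derivative of the latter is $(u^2-P)\,u_x\,y_\xi$. Hence \eqref{energy} holds with
\begin{equation}\label{mu}
\mu=\mathcal T_\#(h\,\ud\xi),\qquad h(\xi)=2\,\alpha_t(\tau(\xi),\xi)^2,\qquad\mathcal T(\xi)=\big(\tau(\xi),y(\tau(\xi),\xi)\big),
\end{equation}
where $\mathcal T$ is defined on $\{\tau<\infty\}$.

\subsection{The uniform bound}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
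\textbf{Step 1.} Let $c$ be real with $|c|>2M$, and let $\lambda=1/(2c)$. The map $\zeta\mapsto\lambda\cA\big((\zeta+n(0))^2\big)$ sends the ball $\|\zeta\|_{L^\infty}\leqslant M$ into itself, with Lipschitz constant $4M|\lambda|<1$. Its fixed point $\zeta_0$ satisfies $\zeta_0'+\zeta_0=\lambda(\zeta_0+n(0))^2$. Define $\zeta(t,\xi)$ by
\begin{equation}\label{zeta}
\zeta_t=(c-U)\,\zeta-\half\zeta^2-B(t,y),\qquad\zeta(0,\cdot)=\zeta_0.
\end{equation}
The functions $U$ and $B$ are bounded in terms of the energy. So $\zeta$ exists as long as it stays bounded, and it is locally absolutely continuous in $\xi$.

\textbf{Step 2.} For $t<\tau(\xi)$ let $f=(\zeta+U)\alpha-2\alpha_t=(\zeta+n)\alpha$. From \eqref{alpha}, \eqref{nB} and \eqref{zeta},
\[
f_t=c\,\zeta\alpha-\half(\zeta+U)f,\qquad\partial_\xi\left[B(t,y)\right]=\half(f-\zeta\alpha)^2-B\alpha^2,\qquad U_\xi=2\alpha\alpha_t.
\]
Differentiating \eqref{zeta} in $\xi$, we find that $Z=\zeta_\xi+\zeta\alpha^2-\lambda f^2$ solves
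\[
Z_t=(c-U-\zeta)\,Z.
\]
Since $Z(0)=0$, we have $Z=0$ up to time $\tau$. In particular $\zeta_\xi=4\lambda\alpha_t^2$ at $t=\tau$. For $t>\tau$, the $\xi$-derivatives of $U$ and $B(t,y)$ vanish. Then $\zeta_\xi$ solves the same linear equation and keeps its sign. In all cases,
\begin{equation}\label{super}
\lambda\left(\zeta_\xi+\zeta\,y_\xi\right)\geqslant\lambda^2(\zeta+n)^2\,y_\xi,
\end{equation}
where the right-hand side is zero when $y_\xi=0$.

\textbf{Step 3.} Take $c>2M$, and let $\zeta^\pm$ be the functions associated with $\pm c$. Consider a time at which both are bounded. Multiplying \eqref{super} by $e^y$ and integrating from $-\infty$, we get $\zeta^-\leqslant0\leqslant\zeta^+$. The function $S=(\zeta^+-\zeta^-)/(2c)$ satisfies
\[
S_\xi+S\,y_\xi\geqslant\frac{(\zeta^++n)^2+(\zeta^-+n)^2}{4c^2}\,y_\xi\geqslant\max\Big(\half S^2,\ \frac{n^2}{4c^2}\Big)\,y_\xi.
\]
If $S>2$ somewhere, then $S$ is unbounded as $y\to+\infty$. Hence $S\leqslant2$ and $|\zeta^\pm|\leqslant4c$, so $\zeta^\pm$ exist for all time.

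The same inequality gives $\cA(n^2)\leqslant4c^2S\leqslant8c^2$. We let $c\to2M$. Finally, $u(x)=\int_x^\infty e^{x-x'}n\,\ud x'$ and $n^2=2(B+B_x)$. Jensen's inequality and an integration by parts give $u^2\leqslant4\sup B\leqslant64M^2$.
\end{proof}

As a consequence, $P$ and $B$ are bounded uniformly in $\ell$, and
\begin{equation}\label{uloc}
\int_x^{x+\ell}\ell^2u_x^2\,\ud x'\leqslant CM^2\ell\qquad\text{for all }t\text{ and }x.
\end{equation}

\subsection{The energy lost by wave breaking}

For a curve $x=X(t)$, we denote by $\delta_X$ the measure $\varphi\mapsto\int\varphi(t,X(t))\,\ud t$.

\begin{lem}\label{lem:break}
Assume that $u(0)\in W^{2,\infty}_{loc}$ and that $m_0=m(0)\geqslant0$ on $[\xi_1,\xi_2]$. Let $X(t)=y(t,\xi_2)$ and $\Omega=\{y(t,\xi_1)<x<X(t)\}$. Then $m$ is locally bounded and nonnegative in $\Omega$. Extended by zero outside $\Omega$, the function $\varrho=\sqrt m$ satisfies
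\begin{equation}\label{rho}
\varrho_t+[u\varrho]_x=-\nu,\qquad\int_x^{x+\ell}\varrho\,\ud x'\leqslant C\sqrt M\,\ell,
\end{equation}
where $\nu\geqslant0$ is carried by the curve $X$. Let $\mu'$ be the part of \eqref{mu} that comes from $\xi\in[\xi_1,\xi_2]$. Then
\begin{equation}\label{law}
\mu'\geqslant2\,g\,\nu-g^2\,\delta_X\qquad\text{for every continuous function }g=g(t).
\end{equation}
If $m_0\leqslant0$ on $[\xi_1,\xi_2]$, the reflected statement holds, with $X(t)=y(t,\xi_1)$.
\end{lem}

\begin{proof}
\textbf{Step 1.} The coefficient $(u^2-P)(t,y)$ and the initial values in \eqref{alpha} are locally Lipschitz in $\xi$. So are $\alpha$ and $\alpha_t$. For almost every $\xi$, the coefficient is differentiable at $\xi$ for almost every $t$. By dominated convergence in the integral form of \eqref{alpha}, $\alpha$ and $\alpha_t$ are then differentiable at $\xi$ for all $t$. For $t<\tau$,
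\[
2\left[\alpha\alpha_{t\xi}-\alpha_t\alpha_\xi\right]_t=\alpha^2\,\partial_\xi\left[(u^2-P)(t,y)\right]=4U\alpha^3\alpha_t-P_x\alpha^4=\left[U\alpha^4\right]_t.
\]
Therefore
\begin{equation}\label{wronsk}
U\alpha^4-2\left(\alpha\alpha_{t\xi}-\alpha_t\alpha_\xi\right)=m_0(\xi)\qquad\text{for }t\leqslant\tau(\xi).
\end{equation}
For $t<\tau$ this is the classical identity $m(t,y)\,y_\xi^2=m_0$.

The zeros of $\alpha(\cdot,\xi)$ are simple. Hence $\tau$ is continuous with values in $(0,\infty]$, and it is locally Lipschitz where it is finite, with $\tau'=-\alpha_\xi/\alpha_t$. Taking $t=\tau$ in \eqref{wronsk}, we obtain the key relation
\begin{equation}\label{key}
h(\xi)\,\tau'(\xi)=-m_0(\xi)\qquad\text{a.e. in }\{\tau<\infty\}.
\end{equation}

\textbf{Step 2.} By \eqref{key} and the continuity of $\tau$, the function $\tau$ is nonincreasing on $[\xi_1,\xi_2]$. So the broken particles form an interval ending at $\xi_2$, and they all lie on the curve $X$. In $\Omega$ the map $y$ is locally bi-Lipschitz and $\varrho(t,y)\,y_\xi=\sqrt{m_0}$. This gives the equation in \eqref{rho}, with $\nu=\mathcal T_\#\big(\sqrt{m_0}\,1_{[\xi_1,\xi_2]}\,\ud\xi\big)$.

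By \eqref{key}, we have $h\geqslant2g(\tau)\sqrt{m_0}-g(\tau)^2|\tau'|$. Since $\tau$ is monotone, $\mathcal T_\#\big(|\tau'|\,1_{[\xi_1,\xi_2]}\,\ud\xi\big)\leqslant\delta_X$. This proves \eqref{law}.

\textbf{Step 3.} Let $I$ be an interval of length at most $1$ in a time slice of $\Omega$, and let $\varphi=\operatorname{dist}(\cdot,\partial I)^{3/4}\in H_0^1(I)$. Testing with $\max(\varphi-\varepsilon,0)$ and letting $\varepsilon\to0$, we get from \eqref{uloc}
\[
\int_Im\,\varphi\,\ud x=\int_I\left(u\varphi+u_x\varphi'\right)\ud x\leqslant CM.
\]
Since $\int_I\varphi^{-1}\,\ud x\leqslant C$, the Cauchy--Schwarz inequality gives the bound in \eqref{rho}.
\end{proof}

\section{The necessary condition}\label{sec:nec}

Fix $c>0$ and $\lambda=1/(2c)$. The Lax pair of \eqref{CH} can be written in Riccati form with the quadratic polynomials
\[
p(\zeta)=\lambda(\zeta+n)^2-\zeta,\qquad r(\zeta)=c\,\zeta-\half\zeta^2-B-\lambda\,u\,(\zeta+n)^2.
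\]
Their coefficients depend on $(t,x)$. In the sense of distributions,
\begin{equation}\label{curv}
\ell\,(p_t-r_x)+p_\zeta\,r-r_\zeta\,p=-2\lambda\ell\mu.
\end{equation}
Indeed, the coefficient of $\zeta^2$ on the left is $\lambda(\ell u_x+n-u)=0$. By the first identity in \eqref{nB}, the coefficient of $\zeta$ is $2\lambda\ell\,(n_t+[un+B]_x)=0$, and the constant term is $\lambda\ell\,([n^2]_t+[un^2+2uB]_x)$.

For a quadratic polynomial $p$, we write $\hat p(\theta)=\cos^2\theta\;p(\tan\theta)$. This is the vector field $p\,\partial_\zeta$ in the variable $\theta=\arctan\zeta$, and it is smooth on $\R$.

\begin{lem}\label{lem:angle}
Fix $\ell$. Let $\varphi\in C_c^\infty((0,\infty)\times\R)$ be nonnegative, with $(x-x_0)\,\varphi_x\leqslant0$ for some $x_0$. Let $p^\varepsilon,r^\varepsilon$ be obtained by mollifying the coefficients of $p,r$ in $(t,x)$. On a rectangle $\Omega$ that contains the support of $\varphi$, let $\theta$ solve
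\[
\ell\,\theta_t=\hat r^\varepsilon(\theta)\quad\text{on }x=x_0,\qquad\ell\,\theta_x=\hat p^\varepsilon(\theta)\quad\text{in }\Omega.
\]
Then
\[
\liminf_{\varepsilon\to0}\iint\left[\hat p^\varepsilon(\theta)\,\varphi_t-\hat r^\varepsilon(\theta)\,\varphi_x\right]\ud x\,\ud t\geqslant0.
\]
\end{lem}

\begin{proof}
Mollifying \eqref{curv} gives the same identity for $p^\varepsilon,r^\varepsilon,\mu^\varepsilon$, up to a remainder $R^\varepsilon$. We claim that the coefficients of $R^\varepsilon$ tend to zero in $L^1(\Omega)$. As $u$ and $B$ are bounded and $n\in L^\infty_tL^2_x$, the only term to examine is
\[
n^\varepsilon\,(un^2)^\varepsilon-(n^2)^\varepsilon\,(un)^\varepsilon.
\]
The function $u$ is $\half$-H\"older continuous in $(t,x)$, because $u_t,u_x\in L^\infty_tL^2_x$. So this term is bounded by $C\sqrt\varepsilon\,|n|^\varepsilon\,(n^2)^\varepsilon$. The factor $\sqrt\varepsilon\,|n|^\varepsilon$ is bounded and tends to zero almost everywhere, while $(n^2)^\varepsilon$ converges in $L^1(\Omega)$. The claim follows.

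Let $Z=\ell\theta_t-\hat r^\varepsilon(\theta)$. It vanishes at $x=x_0$ and satisfies
\[
\ell Z_x=\hat p^\varepsilon_\theta(\theta)\,Z-2\lambda\ell\,\mu^\varepsilon\cos^2\theta+\hat R^\varepsilon(\theta).
\]
The coefficients of $p^\varepsilon$ are bounded in $L^\infty_tL^1_x(\Omega)$, and $\mu^\varepsilon\geqslant0$. By Duhamel's formula, the positive part of $Z\sgn(x-x_0)$ tends to zero in $L^1(\Omega)$. Hence $\liminf\iint Z\varphi_x\geqslant0$. It remains to use $\iint\theta_t\varphi_x=\iint\theta_x\varphi_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nec}]
\textbf{Step 1.} We argue with the defect as in \cite{G2}. Up to a subsequence, $\frac32(u^\ell-w)^2+\half\ell^2(u_x^\ell)^2$ converges weakly to some $d\geqslant0$. The function $d$ is bounded by \eqref{uloc}, and it lies in $L^\infty_tL^1_x$ by the energy inequality. The weak limit of $\sigma^\ell$ is $\frac32w^2+d$. Since $w$ solves \eqref{B}, we get $d_x=0$ and thus $d=0$. This is the strong convergence.

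By Theorem \ref{thm:bound} we can pass to the limit in \eqref{energy}, which gives $[\half w^2]_t+[w^3]_x\leqslant0$. A bounded weak solution of \eqref{B} that satisfies this one inequality is an entropy solution \cite{Pan,DOW}. In particular $w\in BV_{loc}$.

\textbf{Step 2.} The family $u^\ell$ is bounded, $n^\ell\to w$ in $L^2_{loc}$, and $B^\ell\to\half w^2$ in $L^1_{loc}$. So the coefficients of $p$ and $r$ converge in $L^1_{loc}$ to those of
\[
p^w(\zeta)=\lambda(\zeta+w)^2-\zeta\qquad\text{and}\qquad r^w=-(w+c)\,p^w.
\]
Let $\varphi$ be as in Lemma \ref{lem:angle}, with support in $(t_1,t_2)\times\R$. Choose $\varepsilon=\varepsilon(\ell)$ so small that $p^\varepsilon,r^\varepsilon$ have the same limits and that the integral in that lemma is at least $-\ell$. By Lemma \ref{lem:rot}, we have weakly in $L^1(\Omega)$
\[
\hat p^\varepsilon(\theta)\rightharpoonup\half\eta_c(w),\qquad\hat r^\varepsilon(\theta)\rightharpoonup-\half(w+c)\,\eta_c(w).
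\]
Thus \eqref{etac} holds when tested with $\varphi$. We may take for $\varphi$ any translate of a product mollifier whose factor in $x$ is even and unimodal. This proves \eqref{etac} for $c>0$, and the reflection gives the case $c<0$.

\textbf{Step 3.} Multiply \eqref{etac} by $\sqrt{c/2}$ and let $c\to0^+$. With $w^+=\max(w,0)$, we obtain
\[
\big[\sqrt{w^+}\,\big]_t+\big[w\sqrt{w^+}\,\big]_x\leqslant0.
\]
For almost every $t$, each jump of $w(t,\cdot)$ is an approximate jump point of the $BV$ function $w$. Blowing up at such a point gives a pure shock, with $a>b$ and $s=\frac32(a+b)$, that satisfies the same inequality:
\[
(a-s)\sqrt{a^+}-(b-s)\sqrt{b^+}\geqslant0.
\]
If $b\geqslant0$, the left-hand side equals $-\half(\sqrt a-\sqrt b)^3<0$. Hence $b<0$, and $a>0$ by reflection. The inequality now says that $a\geqslant s$, and its reflection says that $s\geqslant b$. This is \eqref{sector}.
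\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The map $y\mapsto y+3T^*u_0(y)$ is strictly increasing, so the minimizers in the Lax--Oleinik formula are unique at time $T^*$. For $t>T^*$, the point $z$ is not a minimizer for any $x$. Hence some $x$ has two minimizers $y_-<z<y_+$, and $w(t,\cdot)$ jumps there. By uniqueness at time $T^*$, we have $y_\pm\to z$ as $t\to T^*$. For all $t$ close to $T^*$, both states of this jump therefore have the sign of $u_0(z)$. This violates \eqref{sector}.
\end{proof}

\section{Precompactness and relative entropies}\label{sec:pre}

From now on we assume the hypotheses of Theorem \ref{thm:conv}. Let $z_1<\dots<z_N$ be the zeros and the jump points of $u_0$. By \eqref{strict}, $u_0$ changes sign at each $z_i$, and $w$ vanishes at each birth point. Also, a characteristic carrying the value $0$ cannot enter a shock except at its birth.

Each $z_i$ therefore gives a curve $\gamma_i$ on $[0,T]$. It is vertical, with $w=0$ on it, until it possibly becomes a shock. These curves are disjoint. In the $N+1$ strips that they bound, $w$ is nonzero and its sign alternates.

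\subsection{The weak limits}

Fix $R$ much larger than $\max|z_i|+MT$. In case (II), $m^\ell(0)=u_0$. In case (I), $m^\ell(0)\to u_0$ in $C^1_{loc}$. So for small $\ell$, the function $m^\ell(0)$ has on $[-R,R]$ the same pattern of signs as $u_0$, with changes at points $z_i^\ell\to z_i$. Lemma \ref{lem:break} applies between consecutive points among $\pm R$ and the $z_i^\ell$. We only use it far from the paths that start at $\pm R$.

By Theorem \ref{thm:bound}, along a subsequence, the paths $y^\ell(t,z_i^\ell)$ converge uniformly to Lipschitz curves $X_1\leqslant\dots\leqslant X_N$. We call \emph{cells} the open regions that these curves bound. We may also assume that
\[
u^\ell,\quad\sigma^\ell,\quad e^\ell,\quad Q^\ell,\quad\varrho^\ell,\quad u^\ell\varrho^\ell,\quad\mu^\ell
\]
converge weakly as measures, and we denote the limits by a bar. By \eqref{uloc} and \eqref{rho}, the first six limits are bounded functions. They satisfy
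\begin{equation}\label{lim}
\ov u_t+\ov\sigma_x=0,\qquad\ov e_t+\ov Q_x=-\ov\mu,\qquad\text{and}\qquad\ov\varrho_t+[\ov{u\varrho}]_x=0\quad\text{in each cell}.
\end{equation}
Since $m^\ell\to\ov u$ in $\mathcal D'$, the function $\ov u$ has in each cell the sign of the momentum.

Let $X=X_i$ have a positive cell on its left and a negative cell on its right. Near $X$, Lemma \ref{lem:break} gives nonnegative measures $\nu_\pm$, carried by $X$, such that
\begin{gather}
\big[\ov\varrho\,1_{\pm(x-X)>0}\big]_t+\big[\ov{u\varrho}\,1_{\pm(x-X)>0}\big]_x=-\nu_\pm,\label{limrho}\\
\ov\mu\geqslant2\,g_-\nu_-+2\,g_+\nu_+-\left(g_-^2+g_+^2\right)\delta_X\label{limlaw}
\end{gather}
for all continuous functions $g_\pm(t)$.

\subsection{Two relative entropies}

For $|v|\leqslant M$, define
\[
E(v)=\ov e-v\,\ov u+\half v^2,\qquad F(v)=\ov Q-v\,\ov\sigma+\half v^3,\qquad D(v)=\ov\sigma-3v\,\ov u+\tfrac32v^2.
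\]
In a cell, and for $v\neq0$ having the sign of that cell, define
\[
\cC(v)=\frac{|\ov u|}{\sqrt{|v|}}-2\,\ov\varrho+\sqrt{|v|},\qquad\cG(v)=\sgn(v)\Big(\frac{\ov\sigma}{\sqrt{|v|}}+\half|v|^{3/2}\Big)-2\,\ov{u\varrho}.
\]
If $v=v(t,x)$ is a Lipschitz solution of \eqref{B}, then \eqref{lim} gives
\begin{gather}
E(v)_t+F(v)_x=-v_x\,D(v)-\ov\mu,\label{relE}\\
\cC(v)_t+\cG(v)_x=-\half|v|^{-3/2}\,v_x\,D(v)\quad\text{in the cell}.\label{relC}
\end{gather}

\begin{lem}\label{lem:ineq}
There is a constant $V=CM$ such that, almost everywhere and for all $v$ as above,
\begin{gather}
0\leqslant D(v)\leqslant3E(v),\qquad|F(v)|\leqslant V\,E(v),\label{ineqE}\\
E(v)\leqslant V\sqrt{|v|}\;\cC(v),\qquad\tfrac14|v|\;\cC(v)\leqslant\sgn(v)\,\cG(v)\leqslant V\,\cC(v).\label{ineqC}
\end{gather}
Moreover, $\ov{u\varrho}=v\,\ov\varrho$ wherever $E(v)=0$.
\end{lem}

\begin{proof}
By continuity in $v$, it suffices to treat a constant $v$. We drop the index $\ell$, set $q=\ell u_x$, and write $\lim$ for weak limits. We have
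\begin{gather*}
E=\lim\half\left[(u-v)^2+q^2\right],\qquad D=\lim\left[\tfrac32(u-v)^2+\half q^2\right],\\
F=\lim\left[\half uq^2-\half v(u-v)^2+(u-v)\;\mathfrak G*\left(u^2-v^2+\half q^2\right)\right].
\end{gather*}
Since $|(u-v)\,\mathfrak G*(u^2-v^2)|\leqslant CM\,[(u-v)^2+\mathfrak G*(u-v)^2]$, this gives \eqref{ineqE}.

By reflection, we may now work in a positive cell with $v>0$. There $\lim m=\ov u$. Moreover $um=u^2+q^2-\half\ell^2[u^2]_{xx}$, so $\lim um=2\,\ov e$. It follows that $\sqrt v\,\cC=\lim(\varrho-\sqrt v)^2$, and that
\begin{align*}
2E=\lim(u-v)(m-v)&=\lim\,(u-v)\left[(\varrho-\sqrt v)^2+2\sqrt v\,(\varrho-\sqrt v)\right]\\
&\leqslant11M\sqrt v\;\cC+E.
\end{align*}
This is the first inequality in \eqref{ineqC}. The same two limits give
\[
\sqrt v\,\cG=\lim\left[u(\varrho-\sqrt v)^2+\half(u-v)^2-\half q^2\right],
\]
which implies the upper bound on $\cG$. They also give
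\begin{align*}
\sqrt v\,\cG&=\lim\left[\half(u+v)\varrho^2-2\sqrt v\,u\varrho+u^2-\half uv+\half v^2\right]\\
&=\lim\left[\frac{u+v}2\Big(\varrho-\frac{2u\sqrt v}{u+v}\Big)^2+\frac{(u-v)^2(2u+v)}{2(u+v)}\right].
\end{align*}
Here we may replace $u$ by its positive part. Indeed, $u-\ell^2u_{xx}\geqslant0$ and the maximum principle give $u\geqslant-o(1)$ locally uniformly in the cell. For $u\geqslant0$, the last bracket is at least $\frac14v(\varrho-\sqrt v)^2$, because
\[
\varrho-\sqrt v=\Big(\varrho-\frac{2u\sqrt v}{u+v}\Big)+\sqrt v\;\frac{u-v}{u+v}.
\]
This is the lower bound on $\cG$. Finally, $|\ov{u\varrho}-v\,\ov\varrho|^2\leqslant2E\,|\ov u|$ by the Cauchy--Schwarz inequality.
\end{proof}

The lower bound on $\cG$ means that defects travel to the right in a positive cell and to the left in a negative one. We will use this at the birth points, where $w_x$ is not bounded.

\section{The limiting case $\ell\to0$}\label{sec:conv}

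We want to show that $E(w)=0$. Let $t_1\in[0,T]$ be the largest time such that $E(w)=0$ almost everywhere in $(0,t_1)\times\R$, and assume that $t_1<T$. Below, $\delta>0$ is small, and no shock is born in $(t_1,t_1+\delta]$.

\begin{lem}\label{lem:trace}
We have $X_i(t_1)=\gamma_i(t_1)$. As $t\downarrow t_1$, in the weak sense, $\ov u(t)\to w(t_1)$ and $\ov e(t)\to\half w(t_1)^2$. Near the points $\gamma_i(t_1)$, we also have $\ov\varrho(t)\to\sqrt{|w(t_1)|}$.
\end{lem}

\begin{proof}
By \eqref{lim}, $\ov u$ and $\ov\varrho$ are weakly continuous in time, while $\ov e\geqslant\half\ov u^2$ can only jump down. This proves the claims on $\ov u$ and $\ov e$, and it proves the whole lemma if $t_1=0$.

Let $t_1>0$. For $t\leqslant t_1$, the function $\ov u(t)=w(t)$ changes sign at the $N$ points $\gamma_i(t)$, and it can change sign only at the points $X_i(t)$. Hence $X_i=\gamma_i$ on $[0,t_1]$.

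By Lemma \ref{lem:ineq}, both $\ov\varrho$ and $\sqrt{|w|}$ solve $f_t+[wf]_x=0$ in each strip, with the same initial value. The field $w$ is locally Lipschitz there, so it suffices to check that its backward trajectories stay in the strip. They cannot reach a vertical part of $\gamma_i$, where $w$ is Lipschitz and zero. They move away from a shock because $a>s>b$. This remains true near a birth point, where $w(t,\cdot)$ is decreasing by Lemma \ref{lem:birth}. Thus $\ov\varrho=\sqrt{|w|}$ up to time $t_1$.
\end{proof}

Let $\Sigma$ be the finite set of positions of the shocks and birth points at time $t_1$. We apply Lemma \ref{lem:gron} to \eqref{relE} with $v=w$, on trapezoids with slopes $\pm V$, and we use \eqref{ineqE}. This gives
\begin{equation}\label{outside}
E(w)=0\qquad\text{for }t_1<t<t_1+\delta\quad\text{and}\quad\operatorname{dist}(x,\Sigma)>V(t-t_1).
\end{equation}
It remains to study a neighborhood of each point of $\Sigma$. We translate this point to $x=0$ and write $X$ and $\gamma$ for the corresponding curves. We fix a small $r>0$, and then take $\delta$ much smaller than $r/V$.

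\subsection{Propagation of a shock}

\begin{lem}\label{lem:shock}
If $w(t_1,\cdot)$ jumps at $0$, then $E(w)=0$ near $x=0$ for $t_1<t<t_1+\delta$.
\end{lem}

\begin{proof}
\textbf{Step 1.} Extend the restrictions of $w(t_1,\cdot)$ to $(-r,0)$ and to $(0,r)$ by constants, so as to obtain two Lipschitz functions on $\R$. Let $v_->0$ and $v_+<0$ be the Lipschitz solutions of \eqref{B} on $[t_1,t_1+\delta]$ with these data. Set
\[
a(t)=v_-(t,X(t)),\qquad b(t)=v_+(t,X(t)),\qquad s=\tfrac32(a+b),
\]
and define $g_\pm(t)$ by \eqref{g}. These functions are Lipschitz. By \eqref{strict}, they are bounded below by a positive constant if $\delta$ is small. We do not know yet that $\dot X=s$.

Let $(v,g)=(v_\pm,g_\pm)$ for $\pm(x-X)>0$, and define
\[
H=E(v)+g\,\cC(v),\qquad\cH=F(v)+g\,\cG(v).
\]
By Lemma \ref{lem:ineq}, we have $H\geqslant0$ and $|\cH|\leqslant VH$. On each side of $X$, \eqref{relE} and \eqref{relC} give
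\begin{equation}\label{H}
H_t+\cH_x\leqslant CH.
\end{equation}

\textbf{Step 2.} We show that \eqref{H} holds across $X$. Write
\[
H=\ov e+\Lambda\,\ov u-2g\,\ov\varrho+H_0,\qquad\cH=\ov Q+\Lambda\,\ov\sigma-2g\,\ov{u\varrho}+\cH_0,
\]
where
\[
\Lambda=-v+\frac{g\sgn v}{\sqrt{|v|}},\qquad H_0=\half v^2+g\sqrt{|v|},\qquad\cH_0=\half v^3+\half g\,v\sqrt{|v|}.
\]
Both traces of $\Lambda$ on $X$ are equal to $-s$. So $\Lambda$ is Lipschitz across $X$, and the terms containing it put no mass on the curve.

The traces of $H_0$ are $\frac32a^2-sa$ and $\frac32b^2-sb$. They are equal by \eqref{RH}, so the unknown speed $\dot X$ does not appear. The traces of $\cH_0$ are $a^3-\half sa^2$ and $b^3-\half sb^2$.

By \eqref{lim}, \eqref{limrho} and \eqref{RH}, the part of $H_t+\cH_x$ carried by $X$ is therefore
\[
-\ov\mu|_X+2\,g_-\nu_-+2\,g_+\nu_+-\left(g_-^2+g_+^2\right)\delta_X.
\]
It is nonpositive by \eqref{limlaw}.

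\textbf{Step 3.} By Lemmas \ref{lem:trace} and \ref{lem:gron}, $H=0$ for $|x|<r-V(t-t_1)$. There we have $\ov u=v$, $\ov e=\half v^2$ and $\ov\sigma=\frac32v^2$. Thus $v$ is a piecewise Lipschitz weak solution of \eqref{B} whose only jump is downward, so it is an entropy solution. By Kruzhkov's local uniqueness theorem \cite{Daf}, $v=w$ near $x=0$.
\end{proof}

\subsection{Formation of a shock}

\begin{lem}\label{lem:form}
If $(t_1,0)$ is a birth point, then $E(w)=0$ near $x=0$ for $t_1<t<t_1+\delta$.
\end{lem}

\begin{proof}
\textbf{Step 1.} Let $Y$ be a Lipschitz curve on $[t_1,t_2]\subset[t_1,t_1+\delta]$ such that
\[
-r/2<Y<\gamma,\qquad Y\leqslant X,\qquad\dot Y\leqslant\tfrac15\,w(t,Y).
\]
We claim that $E(w)=0$ in the region $-r+V(t-t_1)<x<Y(t)$. This region lies in a positive cell, and there $w$ is Lipschitz and bounded below by a positive constant. By \eqref{relC} and Lemma \ref{lem:ineq},
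\[
\cC(w)_t+\cG(w)_x\leqslant C\,\cC(w),\qquad\tfrac14\,w\;\cC(w)\leqslant\cG(w)\leqslant V\,\cC(w).
\]
Lemmas \ref{lem:trace} and \ref{lem:gron} give $\cC(w)=0$, and hence $E(w)=0$. The reflected statement holds on the right.

\textbf{Step 2.} Let $Y_-=\gamma-\varepsilon$ and $Y_+$ be the curves of Lemma \ref{lem:birth}. At time $t_1$ we have $Y_-<X<Y_+$. Suppose that $X$ meets one of these curves for the first time at $t_2\leqslant t_1+\delta$, say $X(t_2)=Y_+(t_2)$. The other case is symmetric.

By Step 1, on both sides of the strip $[Y_-,Y_+]$ we have $\ov u=w$ and $\ov\sigma=\frac32w^2$ up to time $t_2$. Conservation of mass for $\ov u$ and for $w$ then gives
\begin{equation}\label{mass}
\int_{Y_-(t_2)}^{Y_+(t_2)}\ov u(t_2,x)\,\ud x=\int_{Y_-(t_2)}^{Y_+(t_2)}w(t_2,x)\,\ud x=0.
\end{equation}
This whole interval lies to the left of $X(t_2)$, so $\ov u(t_2)\geqslant0$ on it.

On the other hand, $X-Y_-$ is bounded below by a positive constant on $[t_1,t_2]$. So Step 1 also applies to $Y_-+\beta$ for some small $\beta>0$. Then $\ov u(t_2)=w(t_2)>0$ on $(Y_-,Y_-+\beta)$, which contradicts \eqref{mass}.

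Hence $Y_-<X<Y_+$ on $[t_1,t_1+\delta]$, and $E(w)=0$ on both sides of the strip by Step 1. As $\delta$ does not depend on $\varepsilon$, we conclude by letting $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
By \eqref{outside} and Lemmas \ref{lem:shock} and \ref{lem:form}, $E(w)=0$ up to time $t_1+\delta$. This contradicts the choice of $t_1$, so $t_1=T$. The subsequence was arbitrary. Therefore $u^\ell\to w$ and $\ell u_x^\ell\to0$ in $L^2_{loc}([0,T]\times\R)$ for the whole family.

By \eqref{CHw}, $u^\ell(t)\rightharpoonup w(t)$ uniformly on $[0,T]$. Let $\chi(x)\geqslant0$ be a test function. By \eqref{energy} and \eqref{uloc}, the function $t\mapsto\int\chi\,e^\ell(t)\,\ud x-Ct$ is nonincreasing. Moreover, $\int\chi\,e^\ell\,\ud x$ converges at $t=0$ and in $L^1(0,T)$ to the continuous function $\half\int\chi w^2\,\ud x$. Hence
\[
\limsup_{\ell\to0}\ \sup_{t\in[0,T]}\int\chi\left(e^\ell-\half w^2\right)\ud x\leqslant0.
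\]
It follows that $\int\chi\,[(u^\ell-w)^2+\ell^2(u_x^\ell)^2]\,\ud x\to0$ uniformly on $[0,T]$. The other values of $p$ follow from Theorem \ref{thm:bound}.
\end{proof}

\appendix
\section{Some auxiliary lemmas}

The first lemma restates the construction of Bressan and Constantin \cite{BC}. By \cite{Jam}, it describes every dissipative solution. We label particles by their initial position. The angle $2\arctan u_x$ used in \cite{BC} is $2\arctan(2\alpha_t/\alpha)$.

\begin{lem}[\cite{BC,Jam}]\label{lem:BC}
Let $u$ be a dissipative solution with $\ell=1$. There is a continuous map $y(t,\xi)$ with $y(0,\xi)=\xi$, such that each $y(t,\cdot)$ is nondecreasing, onto and locally absolutely continuous. With $U=u(t,y)$, it satisfies
\begin{equation}\label{alpha}
y_t=U,\qquad U_t=-P_x(t,y),\qquad\alpha_{tt}=\half(u^2-P)(t,y)\,\alpha.
\end{equation}
The last equation defines $\alpha$, with $\alpha(0,\xi)=1$ and $\alpha_t(0,\xi)=\half u_x(0,\xi)$. Let $\tau(\xi)\in(0,\infty]$ be the first zero of $\alpha(\cdot,\xi)$. Then, for almost every $\xi$,
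\[
(y_\xi,U_\xi)=(\alpha^2,\,2\alpha\alpha_t)\quad\text{for }t<\tau(\xi),\qquad(y_\xi,U_\xi)=(0,0)\quad\text{for }t\geqslant\tau(\xi).
\]
\end{lem}

\begin{lem}\label{lem:rot}
Let $w$ be bounded on a rectangle $\Omega$, let $c>0$, and let $p^w(\zeta)=(\zeta+w)^2/(2c)-\zeta$. Let $p^\ell$ be quadratic polynomials whose coefficients converge in $L^1(\Omega)$ to those of $p^w$. If $\ell\,\theta^\ell_x=\hat p^\ell(\theta^\ell)$, then $\ell\,\theta_x^\ell\rightharpoonup\half\eta_c(w)$ weakly in $L^1(\Omega)$.
\end{lem}

\begin{proof}
For a constant $k$, the discriminant of $p^k$ is $1-2k/c$. If it is nonnegative, the equation $\theta'=\hat p^k(\theta)$ has an equilibrium. Otherwise, $\theta$ gains $\pi$ over the length $\int_\R\ud\zeta/p^k=2\pi/\eta_c(k)$. In both cases, the increment of $\theta$ over a length $L$ differs from $\half L\,\eta_c(k)$ by at most $\pi$.

Fix $t$. Let $I$ be an interval of length $L\ell$, and let $k$ be the mean of $w(t,\cdot)$ on $I$. By Gronwall's lemma,
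\[
\Big|\int_I\left(\ell\,\theta_x^\ell-\half\eta_c(k)\right)\ud x\Big|\leqslant\pi\ell+Ce^{CL}\int_I\left(|p^\ell-p^w|+|w-k|\right)\ud x,
\]
where $|p^\ell-p^w|$ is the distance between the coefficients. We sum over adjacent intervals, integrate in $t$, and let $\ell\to0$ and then $L\to\infty$. This gives the convergence of the integrals over all subrectangles. It is enough, because $\ell\,\theta_x^\ell$ is bounded up to a term that tends to zero in $L^1(\Omega)$.
\end{proof}

\begin{lem}\label{lem:gron}
Let $H\geqslant0$ and $\cH$ be bounded in $\{t_1<t<t_2,\ Y_1(t)<x<Y_2(t)\}$, where $Y_1,Y_2$ are Lipschitz, and let $H_t+\cH_x\leqslant CH$ there. Assume that $\cH\leqslant\dot Y_1H$ near $Y_1$ and that $\cH\geqslant\dot Y_2H$ near $Y_2$. If $H(t)\rightharpoonup0$ as $t\downarrow t_1$, then $H=0$.
\end{lem}

\begin{proof}
We test with cut-off functions of $x-Y_1(t)$ and of $Y_2(t)-x$. The terms containing their derivatives have a favorable sign, and Gronwall's lemma applies.
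\end{proof}

\begin{lem}\label{lem:birth}
Let $(t_1,0)$ be a birth point with $z=0$ and $u_0(0)=0$, and let $\gamma$ be its shock. Near this point, $w(t,\cdot)$ is decreasing. Moreover, there is $\delta>0$ such that, for all small $\varepsilon>0$, the conditions
\[
Y_-=\gamma-\varepsilon,\qquad Y_+>\gamma,\qquad\int_{Y_-}^{Y_+}w\,\ud x=0
\]
define Lipschitz curves on $[t_1,t_1+\delta]$ with $|\dot Y_\pm|\leqslant\frac18|w(t,Y_\pm)|$. As $\varepsilon\to0$, $Y_+\to\gamma$.
\end{lem}

\begin{proof}
Near the birth point, the backward characteristics end near $y=0$, where $u_0$ is decreasing. Thus $w(t,\cdot)$ is decreasing, positive on the left of $\gamma$ and negative on its right. This defines $Y_+$ and shows that $Y_+\to\gamma$.

Let $\vartheta=3(t-t_1)\geqslant0$. The characteristic that carries the value $k$ is at $x=\vartheta k-G(k)$, where
\[
G(k)=-u_0^{-1}(k)-3t_1k,\qquad G'(k)\sim\kappa'k^{2p},\qquad\kappa'>0.
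\]
On this characteristic, the primitive of $w$ given by the Lax--Oleinik formula equals $\int_0^{u_0^{-1}(k)}u_0\,\ud y+\frac32tk^2$. Its derivative in $k$ is $k\,(\vartheta-G'(k))$, and it is continuous across the shock. Hence
\begin{equation}\label{area}
\int_{k_+}^{k_-}k\left(\vartheta-G'(k)\right)\ud k=0,
\end{equation}
both for $k_\pm=w(t,Y_\pm)$ and for $(k_-,k_+)=(a,b)$.

In either case, let $K=\max|k_\pm|$, so that $K\geqslant\max(a,|b|)$. For $t>t_1$ we have $\vartheta\,(a-b)=G(a)-G(b)$. It follows that $\vartheta\leqslant(1+o(1))\,\kappa'K^{2p}/(2p+1)$ as $K\to0$. Divide \eqref{area} by $\kappa'K^{2p+2}$. Any limit $(\hat k_-,\hat k_+)$ of $(k_-,k_+)/K$ then satisfies
\[
\Pi(\hat k_-)=\Pi(\hat k_+),\qquad\Pi(k)=\frac{\hat\vartheta\,k^2}2-\frac{k^{2p+2}}{2p+2},\qquad0\leqslant\hat\vartheta\leqslant\frac1{2p+1}.
\]
The function $\Pi$ is even, and $\Pi(k)>\Pi(1)$ for $|k|<1$. One of the numbers $|\hat k_\pm|$ equals $1$, so both do.

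Thus $k_+/k_-\to-1$ and $b/a\to-1$ at the birth point. It follows that $\dot Y_-=\frac32(a+b)=o(k_-)$. Differentiating the definition of $Y_+$ gives
\[
k_+\dot Y_+-\tfrac32k_+^2=k_-\dot Y_--\tfrac32k_-^2,
\]
and so $\dot Y_+=o(k_+)$.
\end{proof}

\end{document}
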